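\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\G}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\N}{\mathbf N}
\newcommand{\W}{\mathbf W}
\newcommand{\I}{\mathbf I}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\capa}{\operatorname{cap}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The singular Yamabe problem on the CR sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 Mathematics Subject Classification: Primary 35H20, 32V20, Secondary 31C15, 35J61}

\begin{abstract}
We determine which closed subsets of the CR sphere $S^{2n+1}$, with more than one point,
have a complement carrying a complete contact form of constant positive Webster scalar curvature.
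They are exactly the sets of zero $(\frac{n+2}{n+1},n+1)$-capacity. The proof combines Wolff's
inequality and an iterated potential estimate on Carnot groups with a fixed point construction of
infinite chains of bubbles. It follows that every finite set with at least two points is admissible,
and that a knot in $S^3$ is admissible if and only if it is Legendrian. We also obtain weak solutions of the
Yamabe equation on the Heisenberg group with an arbitrary closed singular set.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the singular Yamabe problem in CR geometry, which asks for a
description of the open subsets of the CR sphere that carry a complete contact form of constant Webster
scalar curvature. We solve it for positive curvature whenever the removed set has more than one point.
The case of zero curvature, and the existence of weak solutions with a prescribed singular set, are settled along the way.

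Let $\G$ be a non-abelian Carnot group, so that its homogeneous dimension $M$ is at least $4$. Let
$X=(X_j)$ be an orthonormal basis of the horizontal layer, $L=-\sum X_j^2$ the sub-Laplacian, and $d$
the Carnot--Carath\'eodory distance. We use exponential coordinates, and we write $\delta_t$ for the dilations,
$B_t(x)$ for the open balls, and $|x|=d(x,0)$. Put
$$\gamma=\frac{M-2}{2},\qquad q=\frac{M+2}{M-2}=1+\frac2\gamma .$$
For a closed set $F\subset\G$ we consider the critical Lane--Emden equation
\begin{equation}\label{Y}
Lu=u^q,\quad u>0\qquad\text{in }\G\setminus F,
\end{equation}
under the following condition at $F$ and at infinity.

\begin{definition}\label{complete}
The $u$-length of a horizontal curve is $\int u^{1/\gamma}\,ds$. A positive continuous function $u$ on
an open set $\Omega$ is complete if every horizontal curve $[0,1)\to\Omega$ of finite $u$-length
lies in a compact subset of $\Omega$.
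\end{definition}

On the Heisenberg group $\HH^n$ we have $M=2n+2$ and $\gamma=n$. If $\vartheta_0$ is the standard contact form, the Webster
scalar curvature of $u^{2/n}\vartheta_0$ is a fixed positive multiple of $u^{-q}Lu$ (see \cite{JL}).
Definition \ref{complete} says that the Carnot--Carath\'eodory distance of this form is complete, and this is
what we mean by a complete contact form. The Cayley transform identifies $\HH^n$ with $S^{2n+1}$ minus a point.

The Riemannian problem goes back to Schoen and Yau \cite{SY}. Metrics of constant positive scalar curvature
were constructed by Schoen \cite{Sc} off finite sets, and by Mazzeo and Pacard \cite{MP} off unions of
submanifolds. Recent work includes \cite{LZ} on closed subsets of the round sphere and \cite{CM} on finite
subsets of other manifolds. Capacitary criteria are due to Labutin \cite{La} for negative curvature and to
Karakhanyan \cite{Ka} for zero curvature.

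Much less is known in CR geometry. Chanillo and Yang \cite{CY} estimated the Hausdorff dimension of the singular set.
Afeltra \cite{Af} found solutions with two singular points that are periodic under a dilation, and Guidi, Maalaoui and
Martino \cite{GMM} treated complements of equatorial CR spheres. Contact forms can also be lifted from compact
spherical quotients. All these examples rely on symmetry, and we know of no existence theorem even for
a general finite set. One obstacle is that \eqref{Y} does not reduce on $\HH^n$ to an ordinary differential equation in a radial variable.
The Fowler solutions, which model isolated singularities in the Riemannian case, are therefore not available.

For $\alpha>0$ and $s>1$ with $\alpha s<M$, the Riesz and Wolff potentials of a measure $\mu\geq0$ are
$$\I_\alpha\mu(x)=\int\frac{d\mu(y)}{d(x,y)^{M-\alpha}},\qquad
\W_{\alpha,s}\mu(x)=\int_0^\infty\Big[\frac{\mu(B_t(x))}{t^{M-\alpha s}}\Big]^{\frac1{s-1}}\frac{dt}t,$$
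and the Riesz capacity of a compact set $E$ is
$$\dot C_{\alpha,s}(E)=\inf\{\|g\|_{L^s}^s:\ g\geq0,\ \I_\alpha g\geq1\text{ on }E\}.$$
The pair that governs completeness is $\alpha=1+2/M$, $s=M/2$. For this pair we write
$$\capa=\dot C_{\alpha,s},\qquad \W\mu(x)=\W_{\alpha,s}\mu(x)=\int_0^\infty\mu(B_t(x))^{1/\gamma}\,\frac{dt}{t^2}.$$
For closed $F$, $\capa F=0$ means that all compact subsets of $F$ have zero capacity. On $\HH^n$ we have
$(\alpha,s)=(\frac{n+2}{n+1},n+1)$. Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq1$ and let $K$ be a proper closed subset of $S^{2n+1}$ with at least two points. Let $p\in K$, and let
$F\subset\HH^n$ be the image of $K\setminus\{p\}$ under the Cayley transform with pole $p$.
For the standard CR structure the following are equivalent.
\begin{itemize}
\item[(i)] $S^{2n+1}\setminus K$ has a complete contact form of constant positive Webster scalar curvature.
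\item[(ii)] It has a complete contact form of zero Webster scalar curvature.
\item[(iii)] It has a complete contact form of nonnegative Webster scalar curvature.
\item[(iv)] $\capa F=0$.
\end{itemize}
\end{theorem}

When $K$ is a single point, (i) is a question about entire solutions on $\HH^n$, which we do not treat.
For $n=1$ all positive entire solutions are Jerison--Lee bubbles \cite{CLMR}, and these are not complete. Thus on $S^3$ every closed set is accounted for.

\begin{corollary}\label{cor}
For $K$ as above, statement {\rm(i)} holds if $K$ has $\sigma$-finite $n$-dimensional Hausdorff measure for the Carnot--Carath\'eodory
distance. This includes finite and countable closed sets, and compact Legendrian submanifolds.
For a smooth knot $K\subset S^3$, statement {\rm(i)} holds if and only if $K$ is Legendrian.
\end{corollary}

Theorem \ref{main} follows from two results on groups. The first holds in any step.

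\begin{theorem}\label{flat}
Let $F\neq\G$ be closed. If $\G\setminus F$ carries a smooth complete function $u$ with $Lu\geq0$, then $\capa F=0$.
Conversely, if $\capa F=0$, there is such a function with $Lu=0$.
\end{theorem}

For the second we need a model solution. Write $u^{[t]}=t^\gamma u\circ\delta_t$ and $u_\xi(x)=u(\xi x)$.
Both operations preserve the equation $Lu=u^q$.

\begin{definition}\label{bubble}
A nondegenerate bubble is a solution of $LU=U^q$ on $\G$ with the following properties. It is comparable to $(1+|x|)^{-2\gamma}$.
It has a maximum at $0$ with negative definite Euclidean Hessian. Every solution of $L\phi=qU^{q-1}\phi$
with $\phi/U$ bounded is a linear combination of the derivatives of $(U_\xi)^{[t]}$ in $t$ and $\xi$ at $t=1$, $\xi=0$.
\end{definition}

\begin{theorem}\label{exist}
Let $\G$ be a group of step two with a nondegenerate bubble, for instance $\HH^n$. For every nonempty closed $F\subset\G$
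there is a positive $u\in L^q_{\rm loc}(\G)$ with $Lu=u^q$ in the sense of distributions on $\G$, which is smooth on $\G\setminus F$
and essentially unbounded near each point of $F$. If $\capa F=0$, then $u$ can be chosen complete on $\G\setminus F$.
\end{theorem}

Our starting point is the method of Phuc and Verbitsky \cite{PV}, which extends to Carnot groups ideas of \cite{MV} and \cite{KV}.
Dyadic cubes and Wolff's inequality turn an energy condition on a measure $\mu$ into a pointwise bound for an iterated
potential, and that bound gives a solution of $Lu=u^q+\mu$. A measure satisfying their condition has no atoms, and the set $F$
may carry no such measure at all. We use instead a finite sum of point masses on $F$, chosen so that the bound holds above the scale of
their separation while $\W$ stays bounded below on a given compact part of $F$. Each point mass is then replaced by an infinite chain of bubbles, with estimates
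independent of the number of points. This adds a fixed amount to the distance to $F$ and leaves an arbitrarily small error. One application of the
Schauder--Tychonoff theorem removes the errors of infinitely many such steps.

Theorem \ref{flat} is proved in Sect.~\ref{sec3} and the chains are built in Sect.~\ref{sec4}.
The proofs of Theorems \ref{exist} and \ref{main} and of Corollary \ref{cor} close Sect.~\ref{sec5}.

\section{Preliminaries on Carnot groups}\label{sec2}

We write $B_t=B_t(0)$. Unless stated otherwise, the constants $c,C$ and those implied by $\cong$ depend only on $\G$ and, from Sect.~\ref{sec4} on,
on $U$. We fix $\chi\in C_0^\infty(B_1)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_{1/2}$, and we put $\chi_t=\chi\circ\delta_{1/t}$.

The following facts can be found in \cite{Fol} and \cite{BLU}. The fundamental solution $\Gamma$ of $L$ is positive, smooth off $0$,
homogeneous of degree $-2\gamma$, and satisfies $\Gamma(x^{-1})=\Gamma(x)$. Thus $\Gamma_y(x)=\Gamma(y^{-1}x)$ satisfies
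$\Gamma_y\cong d(\cdot,y)^{-2\gamma}$ and $|X\Gamma_y|\leq Cd(\cdot,y)^{-2\gamma-1}$. (For $\Gamma$ a subscript always denotes the pole.)
The potential $\N\mu=\int\Gamma_y\,d\mu(y)$ solves $L\N\mu=\mu$, and for $\mu\geq0$
\begin{equation}\label{layer}
\N\mu(x)\cong\int_0^\infty\frac{\mu(B_t(x))}{t^{2\gamma}}\,\frac{dt}t .
\end{equation}
The weak maximum principle holds on bounded open sets. A nonnegative $u\in L^1_{\rm loc}(\G)$ with $Lu\geq0$ equals $\N(Lu)$ plus a nonnegative
constant a.e. Consequently its mean over a ball is at most $C$ times its essential infimum on that ball.

If $u$ and $Lu$ are bounded on $\Omega$ and $\Omega'\Subset\Omega$, then
\begin{equation}\label{int}
\|u\|_{S^{2,2}(\Omega')}+\|u\|_{C^{1/2}(\Omega')}+\|Xu\|_{C^{1/2}(\Omega')}
\leq C_{\Omega',\Omega}\big(\|u\|_{L^\infty(\Omega)}+\|Lu\|_{L^\infty(\Omega)}\big).
\end{equation}
Here $S^{2,2}$ is the horizontal Sobolev space of order two, and H\"older norms refer to $d$.
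By bootstrapping, positive continuous solutions of \eqref{Y} are smooth.
The triangle inequality gives $\Gamma_x\Gamma_y\leq C\Gamma_y(x)(\Gamma_x+\Gamma_y)$, whence
\begin{equation}\label{3G}
\N(\one_O\Gamma_y)\leq C|O|^{2/M}\,\Gamma_y\qquad\text{for measurable }O\subset\G .
\end{equation}

For each $t>0$, one generation of the dyadic cubes of \cite{SW}, \cite{Chr} is a partition $\mathcal Q_t$ of $\G$ into sets of diameter less than
$t$, each containing a ball of radius $ct$. A cube lies within distance $2t$ of at most $C$ others. Hence for every measure $\nu\geq0$,
\begin{equation}\label{cubes}
\int\nu(B_{2t}(x))^{1/\gamma}\,d\nu(x)\leq C\sum_{Q\in\mathcal Q_t}\nu(Q)^{1+1/\gamma}.
\end{equation}
We use Wolff's inequality in the following form.

\begin{theorem}[{\cite[Theorem 4.11]{PV}}]\label{wolff}
Let $\alpha>0$, $s>1$ and $\alpha s<M$. With constants independent of the measure $\mu\geq0$,
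$$\int(\I_\alpha\mu)^{\frac s{s-1}}\,dx\cong\int\W_{\alpha,s}\mu\,d\mu .$$
\end{theorem}

Together with the dual formula for the capacity \cite[(1.6)]{PV}, it shows that for compact $E$,
\begin{equation}\label{dual}
\capa E>0\iff E\text{ carries a finite measure }\mu\neq0\text{ with }\int\W\mu\,d\mu<\infty .
\end{equation}
In particular, $\capa E=0$ implies $|E|=0$.

A \emph{parameter set} is a nonempty, compact, convex, metrizable subset of a locally convex space. An example is the unit ball $\mathcal B$ of
$L^\infty(\G)$ with the weak$^*$ topology. Countable products of parameter sets are parameter sets.
A \emph{regular family} on $\Omega$ is a continuous map $p\mapsto u_p$ from a metric space to $C(\Omega)$, with the topology of locally uniform convergence,
such that $u_p$ and $Lu_p$ are locally bounded uniformly in $p$. By \eqref{int}, $Xu_p$ is then also locally bounded uniformly in $p$, and continuous in $p$.

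Source terms will be measured by the weight
$$\varpi(x)=\min\{|x|^{-3/2},\,|x|^{-M-1/2}\},\qquad \int\varpi\,(1+\Gamma)\,dx<\infty .$$
A set $\{f:|f|\leq A\varpi\}$ is given the weak$^*$ topology of $f/\varpi$.

\begin{lemma}\label{weight}
Let $\Gamma_*=\min\{1,\Gamma\}$. If $|f|\leq\varpi$, then $|\N f|\leq C\Gamma_*$, and $\N f/\Gamma\to\int f$ at infinity.
The map $f\mapsto\N f/\Gamma_*$ is continuous from $\{|f|\leq\varpi\}$ to the bounded continuous functions with the supremum norm.
\end{lemma}

\begin{proof}
The map $x\mapsto\varpi\Gamma_x/\Gamma_*(x)$ is continuous from $\G$ to $L^1(\G)$, because $\varpi\in L^1\cap L^r$ for some $r>M/2$.
It tends to $\varpi$ as $x\to\infty$. Indeed, the ball $B_{|x|/2}(x)$ contributes $O(|x|^{-1/2})$, and dominated convergence applies outside it.
So its range is relatively compact in $L^1$. A bounded weak$^*$ convergent sequence converges uniformly on such a set.
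\end{proof}

Let $Z$ be the generator of the dilations and $\D=Z+\gamma$. For a smooth $\eta$ whose gradient has compact support in $\G\setminus\{0\}$, put
\begin{align*}
\mathcal P_0(u,\eta)&=\int\Big(\D u\,\langle Xu,X\eta\rangle-\tfrac12|Xu|^2Z\eta\Big)dx,\\
\mathcal P(u,\eta)&=\mathcal P_0(u,\eta)+\frac1{q+1}\int u^{q+1}Z\eta\,dx .
\end{align*}
Both are unchanged when $(u,\eta)$ is replaced by $(u^{[t]},\eta\circ\delta_t)$. The next lemma is a weak form of the Pohozaev identity of \cite{GL}.
The restriction to step two is needed only for this identity and the estimates of its terms. In step two, $Z$ is a combination of the $X_j$ and $[X_i,X_j]$ with smooth
coefficients, so \eqref{int} controls $\D u$ in $L^2_{\rm loc}$.

\begin{lemma}\label{poh}
Let $\G$ have step two. Let $u>0$ be continuous on $\G\setminus\{0\}$, with $Lu$ locally bounded. Then
\begin{equation}\label{P1}
\int(Lu-u^q)\,\eta\,\D u\,dx=\mathcal P(u,\eta),\qquad\eta\in C_0^\infty(\G\setminus\{0\}).
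\end{equation}
Moreover, $\mathcal P_0(a+b\Gamma,\chi)=\gamma ab$ for all constants $a,b$.
\end{lemma}

\begin{proof}
By mollification we may assume that $u$ is smooth. We have $X_j\D=(Z+M/2)X_j$, $\operatorname{div}Z=M$ and $M/(q+1)=\gamma$. Integration by parts gives
$$\int Lu\;\eta\,\D u=\mathcal P_0(u,\eta),\qquad \int u^q\eta\,\D u=-\frac1{q+1}\int u^{q+1}Z\eta,$$
and hence \eqref{P1}. By the first of these identities, $\mathcal P_0(\Gamma,\chi_t)$ is independent of $t$. By scaling it is a multiple of $t^{-2\gamma}$, so it is zero.
Therefore $\mathcal P_0(a+b\Gamma,\chi)=\gamma ab\int\langle X\Gamma,X\chi\rangle=\gamma ab$.
\end{proof}

\section{Wolff's potentials and complete superharmonic functions}\label{sec3}

In this section the step of $\G$ is arbitrary. For a lower semicontinuous $v:\G\to[0,\infty]$ put
$$\mathcal L_r(v,x)=\int_0^r\inf_{d(x,y)=t}v(y)^{1/\gamma}\,dt .$$
A horizontal curve that starts at distance $r$ from $x$ and converges to $x$ has $v$-length at least $\mathcal L_r(v,x)$.
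Thus, if some horizontal curve in $\G\setminus\{x\}$ of finite $v$-length converges to $x$, then
\begin{equation}\label{tail}
\mathcal L_r(v,x)\to0\qquad\text{as }r\to0 .
\end{equation}
On the other hand, $\N\mu(y)\geq c\,\mu(B_t(x))t^{-2\gamma}$ when $d(x,y)=t$, and so
\begin{equation}\label{length}
\mathcal L_r(\N\mu,x)\geq c\,\big(\W\mu(x)-\mu(\G)^{1/\gamma}/r\big).
\end{equation}

The following lemma selects the singular points, one at a time as in a Leja sequence. Part (ii) is the iterated potential condition of \cite[Theorem 1.4]{PV} for the sub-Laplacian.

\begin{lemma}\label{select}
Let $E\neq\emptyset$ be compact with $\capa E=0$. Let $0<\theta<1$, $\ell>0$ and $m=(\theta\ell)^\gamma$. There is a nonempty finite set $\Lambda=\{x_i\}\subset E$,
with mutual distances greater than $\ell$, for which the following holds. Let $\nu$ give mass $m$ to each $x_i$, and let $\mu$ spread each of these masses uniformly over
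$B_{\ell/2}(x_i)$. Then
\begin{itemize}
\item[(i)] $\N\mu\cong m\sum_i(\ell+d(\cdot,x_i))^{-2\gamma}$ and $\N\mu\leq Cm\ell^{-2\gamma}$;
\item[(ii)] $\N[(\N\mu)^q]\leq C\theta^2\,\N\mu$ on $\G$;
\item[(iii)] $\W\nu\geq\theta$ and $\W\mu\geq\theta/2$ on $E$;
\item[(iv)] $\mu(\G)=\nu(\G)\to0$ as $\ell\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $x_1,\dots,x_{i-1}$ have been chosen, and let $\nu_{i-1}$ give mass $m$ to each of them. If possible, choose $x_i\in E$ with
\begin{equation}\label{greedy}
\W\nu_{i-1}(x_i)<\theta .
\end{equation}
A mass $m$ at $y$ has Wolff potential $\theta\ell/d(\cdot,y)$. So the points are more than $\ell$ apart, and the process stops. When it does, $\W\nu\geq\theta$ on $E$.

Let $x\in E$. If $d(x,\Lambda)\leq\ell$, then $\mu(B_{2\ell}(x))\geq m$. Otherwise $\nu(B_t(x))\leq\mu(B_{2t}(x))$ for all $t$. In both cases $\W\mu(x)\geq\theta/2$, which proves (iii).

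If $B_{2t}(x)$ contains $k\geq1$ points of $\Lambda$, then \eqref{greedy} for the last of them gives $(k-1)m\leq(4\theta t)^\gamma$. Therefore
\begin{equation}\label{growth}
\mu(B_t(x))\leq C(\theta t)^\gamma\quad(t>0),\qquad \mu(B_t(x))\leq Cm(t/\ell)^M\quad(t\leq\ell),
\end{equation}
where for $t\leq\ell$ the first bound follows from the second. With \eqref{layer} this gives the upper bound in (i). The equivalence in (i) is immediate.

We next show that the restriction $\mu_B$ of $\mu$ to any ball $B=B_r(x)$ satisfies
\begin{equation}\label{test}
\int\W\mu_B\,d\mu_B\leq C\theta\,\mu(B_{2r}(x)).
\end{equation}
If $r<\ell$, then $\mu(B)\leq Cm$, and $\W\mu_B\leq C\theta$ everywhere by \eqref{growth}. Let $r\geq\ell$. Let $J$ be the set of indices $i$ for which $B_{\ell/2}(x_i)$ meets $B$,
and let $\nu_J$, $\mu_J$ be the corresponding parts of $\nu$, $\mu$. Then $\mu_B\leq\mu_J$ and $m\,\#J\leq\mu(B_{2r}(x))$.
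By \eqref{growth}, the radii $t<\ell$ contribute at most $C\theta m\,\#J$ to $\int\W\mu_J\,d\mu_J$. For $t\geq\ell$, \eqref{cubes} gives
\begin{align*}
\int\mu_J(B_t(y))^{1/\gamma}\,d\mu_J(y)&\leq C\sum_{Q\in\mathcal Q_t}\nu_J(Q)^{1+1/\gamma}\\
&\leq Cm\sum_{i\in J}\Big(\nu_{i-1}(B_t(x_i))^{1/\gamma}+\theta\ell\Big).
\end{align*}
In the last step we listed the points of each cube in their order of selection and used $k^{1+1/\gamma}\leq C\sum_{j=1}^k((j-1)^{1/\gamma}+1)$.
Integrating against $t^{-2}dt$ over $(\ell,\infty)$ and using \eqref{greedy}, we obtain \eqref{test}.

With $q'=(M+2)/4$, \eqref{growth} gives
$$\W_{2,q'}\mu_B(y)=\int_0^\infty\Big[\frac{\mu_B(B_t(y))}{t^\gamma}\Big]^{2/\gamma}\frac{dt}t\leq C\theta\,\W\mu_B(y).$$
Hence, by Theorem \ref{wolff} and \eqref{test},
\begin{equation}\label{test2}
\int(\N\mu_{B_r(x)})^q\,dy\leq C\theta^2\mu(B_{2r}(x)).
\end{equation}
We pass from \eqref{test2} to (ii) by the argument of \cite{MV}. Fix $x$ and put $\Phi(t)=\int_t^\infty\mu(B_r(x))r^{-2\gamma-1}dr$.
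Then $\Phi$ is bounded, and $t^2\Phi(t)^{q-1}\leq C\theta^2$ by \eqref{growth}. On $B_t(x)$ we have $\N\mu\leq\N\mu_{B_{2t}(x)}+C\Phi(t)$. By \eqref{layer} and \eqref{test2},
$$\N[(\N\mu)^q](x)\leq C\theta^2\N\mu(x)+C\int_0^\infty t\,\Phi(t)^q\,dt .$$
The last integral equals $\frac q2\int_0^\infty t^2\Phi^{q-1}|\Phi'|\,dt\leq C\theta^2\Phi(0)\leq C\theta^2\N\mu(x)$. This proves (ii).

Finally, let $\alpha=1+2/M$ and $s=M/2$. There is $g\geq0$ with arbitrarily small $L^s$ norm and $\I_\alpha g\geq2$ on $E$. By lower semicontinuity,
$\I_\alpha g\geq1$ on the support of $\mu$ when $\ell$ is small. Theorem \ref{wolff} and \eqref{test} for a large ball give
$$\mu(\G)\leq\|g\|_{L^s}\|\I_\alpha\mu\|_{L^{s'}}\leq C\|g\|_{L^s}\,\mu(\G)^{1/s'},$$
and (iv) follows.
\end{proof}

We can now treat the linear problem. The extension of $u$ across $F$ below is in the spirit of \cite{SY}. In Euclidean space, the link between $\W$ and completeness is found in \cite{Ka}.

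\begin{proof}[{\bf Proof of Theorem \ref{flat}}]
Let $u$ be complete with $Lu\geq0$ on $\Omega=\G\setminus F$. Enlarging $F$, we may assume that $\Omega$ is connected. Let $\rho$ be the distance from a fixed point of $\Omega$ in the metric
defined by $u$-length. Then $|X\rho|\leq u^{1/\gamma}$ a.e. By the Hopf--Rinow theorem for length spaces, $\eta_R=(1-\rho/R)_+$ has compact support in $\Omega$.

For $k>0$ put $v=(k-u)_+$ on $\Omega$ and $v=0$ on $F$. Then $v$ is a weak subsolution in $\Omega$, and $|X\eta_R|\leq k^{1/\gamma}/R$ on $\{v>0\}$. For $0\leq\zeta\in C_0^\infty(\G)$, Caccioppoli's inequality reads
$$\int\zeta^2\eta_R^2|Xv|^2\leq4\int v^2|X(\zeta\eta_R)|^2,$$
and the right side stays bounded as $R\to\infty$. So $v=\lim\eta_Rv$ has horizontal gradient $\one_\Omega Xv\in L^2_{\rm loc}(\G)$. Testing with $\zeta\eta_R$ and letting $R\to\infty$ gives $Lv\leq0$ on $\G$.

The nonnegative supersolutions $k-v$ increase with $k$, to $u$ on $\Omega$ and to $+\infty$ on $F$. Their means over any ball that meets $\Omega$ stay bounded.
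Hence $|F|=0$, $u\in L^1_{\rm loc}(\G)$ and $Lu\geq0$ on $\G$.

Let $E\subset F$ be compact, and let $\zeta=1$ near $E$. There are a finite measure $\sigma\geq0$ and a constant $C'$ with $u\leq\N\sigma+C'$ a.e.\ on the support of $\zeta$.
The function $\varphi=\zeta\min\{\rho,R\}$, extended by $\zeta R$ on $F$, is Lipschitz with compact support. So $\varphi(x)=\int\langle X\Gamma_x,X\varphi\rangle$, and for $x\in E$,
$$R\leq C\,\I_1(\zeta u^{1/\gamma})(x)+C\,\I_1(|X\zeta|\min\{\rho,R\})(x).$$
Since $\rho<\infty$ a.e., the last term is $o(R)$ by dominated convergence. Thus $\I_1[(\N\sigma)^{1/\gamma}]=\infty$ on $E$. Since $\gamma\geq1$, Jensen's inequality gives
$$\frac1{|B_t|}\int_{B_t(x)}(\N\sigma)^{1/\gamma}\leq C\Big[\sum_{j\geq0}\frac{\sigma(B_{2^jt}(x))}{(2^jt)^{2\gamma}}\Big]^{1/\gamma}
\leq C\sum_{j\geq0}\frac{\sigma(B_{2^jt}(x))^{1/\gamma}}{(2^jt)^2}.$$
Integration in $t$ yields $\I_1[(\N\sigma)^{1/\gamma}]\leq C\,\W\sigma$. Hence $\W\sigma=\infty$ on $E$.

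Suppose that $\capa E>0$, and take $\mu$ from \eqref{dual}. By the $5r$-covering lemma, $\sup_t\sigma(B_t(x))/\mu(B_{5t}(x))<\infty$ for $\mu$-a.e.\ $x$.
Therefore $\W\sigma(x)\leq C_x\W\mu(x)<\infty$ for $\mu$-a.e.\ $x$, a contradiction.

Conversely, let $\capa F=0$. Apply Lemma \ref{select} with $\theta=1/2$ to each nonempty set $F\cap\overline{B_j}$, and obtain $\nu_j$ with $\nu_j(\G)\leq2^{-j}$.
Then $u=1+\sum_j\N\nu_j$ satisfies $Lu=0$ off $F$. By \eqref{length}, $\mathcal L_r(u,x)\geq c/2$ for all $x\in F$ and $r>0$.
A curve in $\G\setminus F$ of finite $u$-length converges in $\G$, and by \eqref{tail} its limit is not in $F$. So $u$ is complete.
\end{proof}

\section{Chains of bubbles and equations with source terms}\label{sec4}

From now on $\G$ has step two and $U$ is a nondegenerate bubble. The maximum principle gives $U=\N(U^q)$. After a dilation we may assume that $\int U^q=1$.
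By Lemma \ref{weight}, $U_\xi/\Gamma\to1$ at infinity, uniformly for bounded $\xi$. The rescaled interior estimates show that $\D U_\xi$ and $\nabla_\xi U_\xi$ are $O(U)$, uniformly for bounded $\xi$.

Let $\mathcal X$ be the Banach space of continuous $\phi$ with norm $\sup|\phi|/U$. Put
$$\mathbf K_\xi\phi=\N(qU_\xi^{q-1}\phi).$$
This operator on $\mathcal X$ is compact by Lemma \ref{weight}, and is norm continuous in $\xi$. It fixes $\D U_\xi$ and the components of $\nabla_\xi U_\xi$.
For $\xi=0$ these functions span $\mathcal K=\ker(1-\mathbf K_0)$, by Definition \ref{bubble}. They are linearly independent, as their values and Euclidean gradients at $0$ show.

Fix a closed complement $\mathcal X'$ of $\mathcal K$. Fix also a space $\mathcal S\subset C_0^\infty(\G\setminus\{0\})$ of dimension $\dim\mathcal K$ whose $L^2$ pairing with $\mathcal K$ is nondegenerate.
If $\Phi=\mathbf K_\xi\Phi$ and $R=O(U^q)$, then by the symmetry of $\Gamma$,
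\begin{equation}\label{orth}
\int qU_\xi^{q-1}\Phi\,(\phi-\mathbf K_\xi\phi)=0,\qquad\int qU_\xi^{q-1}\Phi\,\N R=\int\Phi R .
\end{equation}
It follows that the map
\begin{equation}\label{iso}
\mathcal X'\times\mathcal S\to\mathcal X,\qquad(\phi,\omega)\mapsto\phi-\mathbf K_\xi\phi-\N\omega,
\end{equation}
is injective for $\xi=0$. Being Fredholm of index zero, it is then invertible. We fix a closed Euclidean ball $\Xi$ about $0$, so small that for $\xi\in\Xi$ the map \eqref{iso} is invertible,
the pairing of $\mathcal S$ with $(\D U_\xi,\nabla_\xi U_\xi)$ is nondegenerate, and
\begin{equation}\label{inward}
\langle\xi,\nabla\log U(\xi)\rangle\leq-c\qquad\text{for }\xi\in\partial\Xi .
\end{equation}

For $0<\lambda<1$ we use the weights
$$S(x)=\max\{|x|,|x|^{-1}\},\qquad s(x)=\min\{S(x),\lambda^{-1}\}.$$

\begin{lemma}\label{linear}
For $\xi\in\Xi$ and $R=O(U^q)$ there are $\phi\in\mathcal X$ and $\omega\in\mathcal S$, depending linearly on $R$, with
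\begin{equation}\label{lin}
L\phi=qU_\xi^{q-1}\phi+R+\omega,\qquad\int(R+\omega)\nabla_\xi U_\xi=0 .
\end{equation}
They are continuous in $\xi$ and under bounded weak$^*$ convergence of $R/U^q$. If $|R|\leq s^{2\gamma}U^q$, then $|\phi|\leq Cs^{2\gamma-1}U$ and $\|\omega\|_\infty\leq C$, with $C$ independent of $\lambda$.
\end{lemma}

\begin{proof}
For integers $1\leq j\leq2\gamma$ we have $\N(S^jU^q)\leq CS^{j-1}U$. For $j=1$ this follows from Lemma \ref{weight}. For $j\geq2$, treat separately the part on $B_1$, which is
$O(|x|^{-j-1})$, and the part off $B_1$, which is $O(|x|^{j-M-1})$, and use $\N(|x|^{-b})\cong|x|^{2-b}$ for $2<b<M$.
Since $s^j\leq\min\{S^j,\lambda^{1-j}S\}$, we deduce
$$\N(s^jU^q)\leq Cs^{j-1}U,\qquad1\leq j\leq2\gamma .$$
Thus $|R|\leq s^{2\gamma}U^q$ implies $|\mathbf K_\xi^j\N R|\leq Cs^{2\gamma-1-j}U$ for $0\leq j\leq2\gamma-1$. Let $(\phi',\omega)$ be the preimage of $\mathbf K_\xi^{2\gamma-1}\N R$ under \eqref{iso}, and put
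$$\phi=\phi'+\sum_{j=0}^{2\gamma-2}\mathbf K_\xi^j\N R .$$
Then $\phi-\mathbf K_\xi\phi=\N(R+\omega)$, and the bounds hold. Now \eqref{lin} follows from \eqref{orth}, and continuity from Lemma \ref{weight}.
\end{proof}

The next theorem gives solutions that are singular at $0$ and at infinity and admit a source term.
Infinite chains of bubbles were introduced by Schoen \cite{Sc}, and periodic chains on $\HH^n$ by Afeltra \cite{Af}. Our chains are not periodic, so the spacing of the bubbles could drift.
We prevent this by means of the Pohozaev invariant, whose role at Riemannian ends is known from \cite{KMPS}. The statement keeps the fixed point problem unsolved, so that it can be coupled to others later.

\begin{theorem}\label{chain}
There are $\eps_0,\lambda_0>0$ and a parameter set $Y$ with the following property. Let $\mathcal F=\{f:|f|\leq\eps_0\varpi\}$. There are a continuous map
$T:(0,\lambda_0]\times\mathcal F\times Y\to Y$ and a regular family $w=w(\lambda,f,p)$ on $\G\setminus\{0\}$ such that:
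\begin{itemize}
\item[(i)] $c\max\{|x|^{-\gamma},(\lambda+|x|)^{-2\gamma}\}\leq w\leq C\min\{(\lambda|x|)^{-\gamma},1+\Gamma\}$;
\item[(ii)] as $\lambda\to0$, the functions $\psi=w-1-\Gamma-\N f$ and $X\psi$ tend to zero locally uniformly on $\G\setminus\{0\}$, uniformly in $f$ and $p$;
\item[(iii)] if $T(\lambda,f,p)=p$, then $Lw=\lambda^2w^q+f$ in $\G\setminus\{0\}$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $\kappa=\lambda^\gamma$. Below, $o(1)$ refers to $\lambda\to0$. It is uniform in $f$, $p$ and the index $k$, and for functions it is locally uniform on $\G\setminus\{0\}$.
We shall fix a large constant $C_*$, then $\eps_0$, and then $\lambda_0$.

\emph{Step 1. The family.} Let $Y$ consist of the sequences $p=(\sigma_k,\xi_k,a_k)_{k\in\mathbb Z}$ with $\sigma_k\in\mathcal B$, $\xi_k\in\Xi$, $a_k\in[\frac12,2]$ and $a_0=1$. Define the scales $t_k$ of the bubbles and $\rho_k$ of the necks by
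\begin{equation}\label{scales}
t_1=\lambda,\qquad(t_{k+1}/t_k)^\gamma\,U(\xi_k)=a_k\kappa^2,\qquad\rho_k=\sqrt{t_kt_{k+1}} .
\end{equation}
Thus $t_{k+1}/t_k\cong\lambda^2$ and $t_0^{-\gamma}U(\xi_0)=t_1^\gamma=\kappa$. Apply Lemma \ref{linear} to $\xi_k$ and
$$R_k=C_*\kappa^2s^{2\gamma}U^q\sigma_k .$$
We obtain $\phi_k$ and $\omega_k$ with
\begin{equation}\label{phi}
|\phi_k|\leq CC_*\kappa^2s^{2\gamma-1}U\leq CC_*\lambda U,\qquad\|\omega_k\|_\infty\leq CC_*\kappa^2 .
\end{equation}
Set
$$v_k=U_{\xi_k}+\phi_k,\qquad u=\kappa\,\N f+\sum_{k\in\mathbb Z}v_k^{[1/t_k]},\qquad w=u/\kappa .$$
For small $\lambda$ we have $v_k\cong U$, with constants independent of $C_*$. By Lemma \ref{weight}, $\kappa|\N f|\leq C\eps_0v_1^{[1/t_1]}$. So for small $\eps_0$,
\begin{equation}\label{size}
u\cong\sum_kt_k^\gamma(t_k+|x|)^{-2\gamma},
\end{equation}
which gives (i). The terms of $w$ with $k=0$ and $k=1$ are $1+o(1)$ and $\Gamma+o(1)$, and the other bubbles sum to $o(1)$. Hence $\psi=o(1)$.
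Moreover $|Lv_k|\leq CC_*U^q$, so that
\begin{equation}\label{Lu}
|Lu-\kappa f|\leq CC_*u^q,\qquad|L\psi|\leq CC_*\lambda^2w^q .
\end{equation}
With \eqref{int} this proves (ii). Each term of the series is continuous in $(\lambda,f,p)$, and the series converges locally uniformly on $\G\setminus\{0\}$, uniformly in the parameters. So $w$ is a regular family.

\emph{Step 2. The map $T$.} Write $u^{[t_k]}=v_k+b_k$. By \eqref{scales}, the bubble with index $j$ contributes to $b_k$ at most $(C\kappa^2)^{k-j}$ if $j<k$, and at most $(C\kappa^2)^{j-k}\Gamma$ if $j>k$.
The source contributes at most $C\eps_0\kappa^2$ if $k\geq1$, and at most $C\eps_0\kappa^2\Gamma$ if $k\leq0$. Evaluating the terms $j=k\pm1$ with the help of \eqref{phi}, we find
\begin{equation}\label{bk}
|b_k|\leq C\kappa^2(1+\Gamma),\qquad
\frac{b_k}{\kappa^2}=a_{k-1}+\frac{a_k\,\Gamma}{U(\xi_k)}+O(\eps_0)(1+\Gamma)+o(1).
\end{equation}
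Let $A_k=\{\rho_k/t_k\leq|x|<\rho_{k-1}/t_k\}$. Its radii are comparable to $\lambda$ and $1/\lambda$. Put
$$R_k'=\one_{A_k}(v_k+b_k)^q-U_{\xi_k}^q-qU_{\xi_k}^{q-1}\phi_k .$$
On $A_k$ we have $|b_k|\leq C\kappa^2s^{2\gamma}U\leq CU$. By \eqref{phi},
$$|R_k'|\leq CU^{q-1}|b_k|+CU^{q-2}\phi_k^2\leq C(1+C_*^2\lambda^2)\,\kappa^2s^{2\gamma}U^q\qquad\text{on }A_k .$$
Off $A_k$ we have $\kappa^2s^{2\gamma}\cong1$ and $|R_k'|\leq CU^q$. These constants $C$ do not depend on $C_*$. We can therefore fix $C_*$ so that, for small $\lambda$,
$$\sigma_k'=R_k'/(C_*\kappa^2s^{2\gamma}U^q)\in\mathcal B .$$
Define vectors $F_k$ and numbers $D_k$ by
$$F_k=\int R_k\,\nabla_\xi U_\xi\big|_{\xi=\xi_k},\qquad D_0=0,\qquad D_k-D_{k-1}=\int\omega_k\,\D u^{[t_k]} .$$
Let $\pi$ denote the nearest point projection onto $\Xi$ or onto $[\frac12,2]$, and set
$$T(\lambda,f,p)=\big(\sigma_k',\ \pi(\xi_k+F_k),\ \pi(a_k+D_k)\big)_{k\in\mathbb Z}.$$
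Along a convergent sequence of arguments each $\sigma_k'$ converges a.e., and $F_k$, $D_k$ converge. So $T$ is continuous.

Assume from now on that $T(\lambda,f,p)=p$. Then $R_k=R_k'$, and $Lv_k=\one_{A_k}(u^{[t_k]})^q+\omega_k$. The annuli $\delta_{t_k}A_k$ partition $\G\setminus\{0\}$, so
\begin{equation}\label{proj}
Lu=u^q+\kappa f+\sum_kt_k^{-\gamma-2}\,\omega_k\circ\delta_{1/t_k}.
\end{equation}
It remains to show that every $\omega_k$ is zero.

\emph{Step 3. Translations.} On compact subsets of $\G\setminus\{0\}$ we have $R_k=qU_{\xi_k}^{q-1}b_k+O(\kappa^4)$. The integrand of $\kappa^{-2}F_k$ is dominated by the integrable function $CS^{2\gamma}U^{q+1}$. Also,
$$\int qU_\xi^{q-1}\nabla_\xi U_\xi=\nabla_\xi\int U_\xi^q=0,\qquad
\int qU_\xi^{q-1}\,\Gamma\,\nabla_\xi U_\xi=(\nabla_\xi U_\xi)(0)=\nabla U(\xi).$$
Hence \eqref{bk} gives
$$\kappa^{-2}F_k=a_k\nabla\log U(\xi_k)+O(\eps_0)+o(1).$$
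If $\xi_k\in\partial\Xi$, the equation $\pi(\xi_k+F_k)=\xi_k$ forces $\langle\xi_k,F_k\rangle\geq0$. For small $\eps_0$ and $\lambda$ this contradicts \eqref{inward}. So $\xi_k$ is an interior point, and $F_k=0$.

\emph{Step 4. Dilations.} On the annulus $\{\frac14<|x|<2\}$ we have
$$\kappa^{-1}u^{[\rho_k]}=\alpha_k+\beta_k\Gamma+O(\eps_0)+o(1),$$
where $\alpha_k=\kappa^{-1}(\rho_k/t_k)^\gamma U(\xi_k)$ and $\beta_k=\kappa^{-1}(t_{k+1}/\rho_k)^\gamma$. These numbers are comparable to $1$, and $\alpha_k\beta_k=a_k$.
By \eqref{Lu}, $L$ applied to the remainder is also $O(\eps_0)+o(1)$. Now \eqref{int}, Lemma \ref{poh} and $\kappa^{q+1}=\kappa^2\lambda^2$ give
\begin{equation}\label{flux}
\mathcal P(u,\chi_{\rho_k})=\kappa^2\big(\gamma a_k+O(\eps_0)+o(1)\big).
\end{equation}

By \eqref{size}, $u$ is comparable to a constant on each dyadic annulus, and $u^q+\kappa|f|\leq C|x|^{-2}u$. So \eqref{Lu} and the rescaled estimate \eqref{int} bound the integral of $|\D u|$ over such an annulus by
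$C$ times that of $u$. Using (i) we get
\begin{equation}\label{work}
\kappa\int|f|\,|\D u|\leq C\eps_0\kappa\int\varpi u\leq C\eps_0\kappa^2\int\varpi(1+\Gamma)\leq C\eps_0\kappa^2 .
\end{equation}

Apply \eqref{P1} with $\eta=\chi_{\rho_0}-\chi_{\rho_k}$. On the support of $\omega_j\circ\delta_{1/t_j}$, the function $\eta$ equals $1$ if $0<j\leq k$, equals $-1$ if $k<j\leq0$, and vanishes otherwise.
So the sum in \eqref{proj} contributes exactly $D_k$. From \eqref{flux} and \eqref{work},
$$\kappa^{-2}D_k=\gamma(1-a_k)+O(\eps_0)+o(1),$$
\emph{uniformly in $k$}. For small $\eps_0$ and $\lambda$ it follows that $D_k<0$ if $a_k=2$, and $D_k>0$ if $a_k=\frac12$. Since $\pi(a_k+D_k)=a_k$, we conclude that $D_k=0$ for every $k$.

By Step 3 and \eqref{lin}, $\omega_k$ is orthogonal to $\nabla_\xi U_\xi|_{\xi=\xi_k}$. We have just shown that it is orthogonal to $\D u^{[t_k]}$. Since $u^{[t_k]}=U_{\xi_k}+o(1)$, integration by parts gives
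$|\int\omega_k\D U_{\xi_k}|\leq o(1)\|\omega_k\|_\infty$. By the choice of $\Xi$, $\omega_k=0$ when $\lambda$ is small. Dividing \eqref{proj} by $\kappa$ yields (iii).
\end{proof}

\section{Global solutions and complete contact forms}\label{sec5}

We now attach a chain at each point supplied by Lemma \ref{select}. It is essential that the constant $c_0$ below depends neither on the set nor on the background function.

\begin{proposition}\label{insert}
There is $c_0>0$, depending only on $\G$ and $U$, with the following property. Let $E\neq\emptyset$ be compact with $\capa E=0$, let $O_0\supset E$ be open and bounded, and let $A\geq1$, $\eps>0$. Let
$$\mathcal H=\{h\in C(O_0):\ A^{-1}\leq h\leq A,\ |Xh|+|Lh|\leq A\}.$$
Then there are a nonempty finite set $\Lambda\subset E$, a parameter set $Y'$, a continuous map $T':\mathcal H\times Y'\to Y'$, a regular family $V=V(h,p)\geq0$ on $\G\setminus\Lambda$, and a continuous family $g=g(h,p)\in C(\G)$ such that:
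\begin{itemize}
\item[(i)] $V$ and $g$ vanish outside a fixed compact subset of $O_0$, and $\|V\|_{L^1}+\|g\|_{L^\infty}\leq\eps$;
\item[(ii)] $V$ is comparable to $d(\cdot,\Lambda)^{-\gamma}$ near $\Lambda$, with a neighborhood and constants that may depend on the data but not on $(h,p)$;
\item[(iii)] $\mathcal L_\eps(V,x)\geq c_0$ for all $x\in E$, where $V=+\infty$ on $\Lambda$;
\item[(iv)] if $T'(h,p)=p$, then $LV=(h+V)^q-h^q-g$ in $O_0\setminus\Lambda$.
\end{itemize}
\end{proposition}

\begin{proof}
We shall fix small constants $\tau$, $\eta$, $\theta$, in this order, depending only on $\G$ and $U$, with $\theta^2\leq\eta$. Since $|E|=0$, we can then fix an open set $O$ with
$$E\subset O\Subset O_0,\qquad A^{q-1}|O|^{2/M}\leq\eta .$$
Fix $\zeta\in C_0^\infty(O)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on the $\eps'$-neighborhood of $E$, for some $0<\eps'\leq\eps$.
Finally, take $\Lambda=\{x_i\}$, $m$, $\nu$, $\mu$ from Lemma \ref{select}, with $\ell$ small in terms of all the preceding data.

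\emph{Step 1. The scale at each point.} Put $G=\N\nu$ and $G_i=G-m\Gamma_{x_i}$. For $h\in\mathcal H$ define
$$a_i=h(x_i)+G_i(x_i),\qquad r_i=(m/a_i)^{1/(2\gamma)},\qquad\lambda_i=\theta\ell/r_i .$$
For small $\ell$ we have $A\leq m\ell^{-2\gamma}$, so Lemma \ref{select}(i) gives $a_i\leq Cm\ell^{-2\gamma}$. Also $a_i\geq1/A$, and $a_i\geq m\Gamma_{x_j}(x_i)$ for $j\neq i$. Hence
\begin{equation}\label{ri}
c\ell\leq r_i\leq(Am)^{1/(2\gamma)},\qquad r_i\leq Cd(x_i,x_j)\quad(j\neq i),\qquad\lambda_i\leq C\theta .
\end{equation}
In particular $\max r_i\to0$ as $\ell\to0$. For small $\tau$ the balls $B_{4\tau r_i}(x_i)$ are disjoint, and for small $\ell$ they lie in $O$. Let $B^i=B_{\tau r_i}(x_i)$.
When working near $x_i$ we write
$$\hat\varphi(x)=a_i^{-1}\varphi(x_i\,\delta_{r_i}x).$$
This turns $m\Gamma_{x_i}$ into $\Gamma$. Moreover $r_i^2a_i^{q-1}=\lambda_i^2$, so it turns $L\varphi=\varphi^q$ into $L\hat\varphi=\lambda_i^2\hat\varphi^q$.

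The function $H_i^0=\hat h+\hat G_i$ equals $1$ at the origin. By \eqref{ri} and the bound for $X\Gamma$,
$$|H_i^0-1|\leq C\tau,\qquad|XH_i^0|+|LH_i^0|\leq C\qquad\text{on }B_{4\tau},$$
with $C$ independent of $\tau$. Suppose that a function $z$ satisfies
\begin{equation}\label{zsmall}
|\hat z|+|X\hat z|+|L\hat z|\leq\tau\qquad\text{on }B_{2\tau},
\end{equation}
and put
$$H_i=H_i^0+\hat z,\qquad f_i=L\big(\chi_{2\tau}(H_i-1)\big).$$
Then $|f_i|\leq C/\tau$, and $f_i$ is supported in $B_{2\tau}$, where $\varpi\geq(2\tau)^{-3/2}$. We fix $\tau$ so small that $f_i\in\mathcal F$ and $\frac12\leq H_i\leq2$ on $B_{2\tau}$.
We also require that $\Gamma\geq6$ and $w\geq6$ on $B_\tau$, for all $w$ in Theorem \ref{chain} with $\lambda\leq\tau$. From here on constants may depend on $\tau$.

\emph{Step 2. The interaction of the points.} Choose $C_1=C_1(q)$ so that $(a+b)^q-a^q\leq C_1(A^{q-1}t+t^q)$ for $0\leq a\leq A$ and $0\leq b\leq2t$. Put
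$$\rho=\eta\sum_ia_ir_i^{-2}\,\one_{B^i}+C_1\big(A^{q-1}G+G^q\big)\one_{O\setminus\bigcup B^i}.$$
We claim that
\begin{equation}\label{major}
\N\rho\leq C\eta\,G\qquad\text{on }\G .
\end{equation}
For the first sum this holds term by term, since $a_ir_i^{-2}=mr_i^{-M}$. For $A^{q-1}G$ it follows from \eqref{3G} and the choice of $O$.
Off the balls $B^i$ we have $d(\cdot,\Lambda)\geq c\ell$, so $G\leq C\N\mu$ there, while $\N\mu\leq CG$ everywhere. By Lemma \ref{select}(ii), the term $G^q$ contributes at most $C\theta^2G$. This proves \eqref{major}.

For $\sigma\in\mathcal B$ let $z=\N(\sigma\rho)$, so that $|z|\leq C\eta G$. On $B_{4\tau}$ we have
$$|L\hat z|\leq\eta+C(A^{q-1}r_i^2+\lambda_i^2)\leq C\eta,$$
and $|\hat z|\leq C\eta$ on $\partial B_{4\tau}$. By the maximum principle and \eqref{int}, $|\hat z|+|X\hat z|\leq C\eta$ on $B_{2\tau}$.
We fix $\eta$ so that \eqref{zsmall} holds and $|z|\leq G/2$.

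\emph{Step 3. Attaching the chains.} Take $\theta$ so small that $\lambda_i\leq\min\{\lambda_0,\tau\}$. Let $Y'=\mathcal B\times Y^\Lambda$. For $p=(\sigma,(p_i))\in Y'$, let $w_i$ and $\psi_i$ be the functions of Theorem \ref{chain} at $(\lambda_i,f_i,p_i)$.
Since $\N f_i=\chi_{2\tau}(H_i-1)$,
$$\psi_i=w_i-H_i-\Gamma\qquad\text{on }B_\tau\setminus\{0\}.$$
Define $\Theta_i$ by $\hat\Theta_i=\chi_\tau\psi_i$, and set
$$v=G+z+\sum_i\Theta_i .$$
Off the balls $B^i$ we have $G/2\leq v\leq2G$. On $B_\tau$, by the choice of $\tau$,
\begin{equation}\label{inside}
\hat v-\hat G_i=\chi_\tau(w_i-H_i)+(1-\chi_\tau)\Gamma+\hat z\cong\chi_\tau w_i+(1-\chi_\tau)\Gamma .
\end{equation}
Since $\lambda_ir_i=\theta\ell\leq\ell$, Theorem \ref{chain}(i) and Lemma \ref{select}(i) now give
\begin{equation}\label{twosided}
c\,\N\mu\leq v\leq CG\qquad\text{on }\G\setminus\Lambda .
\end{equation}

Define $\Sigma_i$ by
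$$r_i^2\hat\Sigma_i=\lambda_i^2\chi_\tau w_i^q-2\langle X\chi_\tau,X\psi_i\rangle+\psi_iL\chi_\tau .$$
If $T(\lambda_i,f_i,p_i)=p_i$, then $L\Theta_i=\Sigma_i$ off $x_i$. Put
$$R=\one_O\big[(h+v)^q-h^q\big]-\sum_i\Sigma_i .$$
Off the balls $B^i$ we have $|R|\leq\rho$, by the choice of $C_1$. On $B_{\tau/2}$ we have $\hat h+\hat v=w_i$, and so $r_i^2\hat R=-\lambda_i^2\hat h^q$. On $B_\tau\setminus B_{\tau/2}$,
$$r_i^2|\hat R|\leq C\big(\lambda_i^2+|\psi_i|+|X\psi_i|\big).$$
By Theorem \ref{chain}(ii) and $\lambda_i\leq C\theta$, we can fix $\theta$ so that $r_i^2|\hat R|\leq\eta$ on $B_\tau$. Then $|R|\leq\rho$ a.e.\ on $\G$. With the convention $0/0=0$, set
$$T'(h,p)=\big(R/\rho,\ (T(\lambda_i,f_i,p_i))_i\big)\in Y' .$$
At a fixed point $Lz=R$, and hence
\begin{equation}\label{veq}
Lv=(h+v)^q-h^q\qquad\text{in }O\setminus\Lambda .
\end{equation}

To check continuity, let $(h,p)$ run through a convergent sequence. Then $a_i$, $r_i$ and $\lambda_i$ converge, and $\rho$ converges boundedly and a.e. So $\sigma\rho$ converges weak$^*$, and $z$ converges uniformly by Lemma \ref{weight}.
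It follows that $f_i$ converges in $\mathcal F$, and that $w_i$, $\psi_i$, $X\psi_i$ converge locally uniformly. Therefore $R/\rho$ converges a.e. Thus $T'$ is continuous and $v$ is a regular family on $\G\setminus\Lambda$.

\emph{Step 4. Localization.} Put $V=\zeta v$ and
$$g=(h+\zeta v)^q-h^q-\zeta\big[(h+v)^q-h^q\big]+2\langle X\zeta,Xv\rangle-vL\zeta .$$
Then (iv) follows from \eqref{veq}. The function $g$ vanishes off the support of $\zeta$ and on the $\eps'$-neighborhood of $E$.
For small $\ell$, at distance more than $\eps'/2$ from $E$ we have $v=G+z$ and $|v|+|Lv|\leq C'\nu(\G)$, with $C'$ independent of $\ell$, $h$, $p$.
So (i) follows from \eqref{int}, \eqref{twosided} and Lemma \ref{select}(iv). Statement (ii) follows from \eqref{inside} and Theorem \ref{chain}(i).
Finally, \eqref{twosided}, \eqref{length} and Lemma \ref{select}(iii), (iv) give, for $x\in E$ and small $\ell$,
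$$\mathcal L_\eps(V,x)\geq c\,\mathcal L_{\eps'}(\N\mu,x)\geq c\,\big(\theta/2-\mu(\G)^{1/\gamma}/\eps'\big)\geq c\,\theta/4=:c_0 .\qedhere$$
\end{proof}

With this proposition at hand we turn to the results stated in the Introduction.

\begin{proof}[{\bf Proof of Theorem \ref{exist}}]
On $\HH^n$, in the usual coordinates, the function
$$U(z,t)=c_n\big((1+|z|^2)^2+t^2\big)^{-n/2}$$
solves $LU=U^q$ \cite{JL}. It has the decay and the maximum required in Definition \ref{bubble}. Malchiodi and Uguzzoni \cite{MU} proved that the finite energy solutions of $L\phi=qU^{q-1}\phi$ are exactly the linear combinations of the
derivatives of $U$ under dilations and left translations. A solution with $\phi=O(U)$ has $|X\phi|=O((1+|x|)^{1-M})$ by \eqref{int}, so its energy is finite. Thus $U$ is a nondegenerate bubble.

Now let $\G$ be as in the theorem. We may assume that $0\in F$. Suppose first that $\capa F=0$.

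Apply Theorem \ref{chain} with $\lambda=\lambda_0$. Put $\kappa=\lambda_0^\gamma$, $Y_0=Y$, $\Lambda_0=\{0\}$ and $h_0=\kappa\,w(\lambda_0,f,p_0)$.
We define inductively finite sets $\Lambda_j\subset F$, parameter sets $Y_j$, and regular families $h_j\geq h_0$ on $\G\setminus\Lambda_j$, indexed by $\mathcal F\times Y_0\times\dots\times Y_j$.
Each $h_j$ will be comparable to $d(\cdot,\Lambda_j)^{-\gamma}$ near $\Lambda_j$, uniformly in the parameters.

Given $h_{j-1}$, this last property lets us choose $0<\varrho_j<1/j$ as follows. For all parameters and all $y\in\Lambda_{j-1}$, every horizontal curve from the complement of $B_{1/j}(y)$ to $B_{\varrho_j}(y)$ has $h_{j-1}$-length at least $j$. Let
\begin{equation}\label{Ej}
E_j=\big(F\cap\overline{B_j}\big)\setminus\bigcup_{y\in\Lambda_{j-1}}B_{\varrho_j}(y).
\end{equation}
If $E_j$ is empty, put $V_j=g_j=0$, $\Lambda_j=\Lambda_{j-1}$, and let $Y_j$ be a point. Otherwise choose an open set $O_j\supset E_j$ in the $1/j$-neighborhood of $E_j$, with closure disjoint from $\Lambda_{j-1}$.
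For some $A$, the restrictions of all the functions $h_{j-1}$ to $O_j$ belong to the class $\mathcal H$. Apply Proposition \ref{insert} to $E_j$ and $O_j$ with
$$\eps=\eps_j=2^{-j}\min\{1,\ \kappa\eps_0\inf_{O_j}\varpi\}.$$
This gives $Y_j$, $T_j$, $V_j$, $g_j$ and a finite set, which we add to $\Lambda_{j-1}$ to form $\Lambda_j$. In both cases put $h_j=h_{j-1}+V_j(h_{j-1},p_j)$.

Since $|g_j|\leq2^{-j}\kappa\eps_0\varpi$, the formula
$$(f,p_0,p_1,p_2,\dots)\mapsto\Big(\kappa^{-1}\sum_{j\geq1}g_j,\ T(\lambda_0,f,p_0),\ T_1(h_0,p_1),\ T_2(h_1,p_2),\dots\Big)$$
defines a continuous map of the parameter set $\mathcal F\times\prod_{j\geq0}Y_j$ into itself. By the Schauder--Tychonoff theorem it has a fixed point.
At that point, Theorem \ref{chain}(iii) and Proposition \ref{insert}(iv) give, by induction on $j$,
\begin{equation}\label{hj}
Lh_j=h_j^q+\sum_{i>j}g_i\qquad\text{in }\G\setminus\Lambda_j .
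\end{equation}
Near $\Lambda_j$ we have $h_j=O(d(\cdot,\Lambda_j)^{-\gamma})$, and $\gamma+2<M$. Hence $h_j^q\in L^1_{\rm loc}$, and cutting a test function off at distance $r$ from $\Lambda_j$ changes each term by $o(1)$ as $r\to0$. So \eqref{hj} holds on all of $\G$.

Let $u=h_0+\sum_jV_j$, which is locally integrable because $\|V_j\|_{L^1}\leq2^{-j}$. Test \eqref{hj} with nonnegative functions and let $j\to\infty$. By monotone convergence, $u\in L^q_{\rm loc}$ and $Lu=u^q$ on $\G$.
A compact subset of $\G\setminus F$ meets only finitely many $O_j$. So $u$ is continuous, and hence smooth, off $F$.
The set $\bigcup\Lambda_j$ is dense in $F$. Indeed, if $x\in F$ has positive distance from it, then $x\in E_j$ for large $j$, and \eqref{twosided} bounds $V_j$ near $x$ independently of $j$ (we may take $\nu(\G)\leq1$ at each stage). This contradicts Proposition \ref{insert}(iii).
Thus $u$ is essentially unbounded near each point of $F$.

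We show that $u$ is complete. Consider a horizontal curve in $\G\setminus F$ of finite $u$-length. Since $u\geq c\kappa|x|^{-\gamma}$, the function $\log|x|$ is bounded along it. So the curve has finite length and converges to a point $x$.
Suppose that $x\in F$. For large $j$ we have $|x|\leq j$, the curve starts at distance more than $1/j$ from $F$, and its $u$-length is less than $j$. Since $u\geq h_{j-1}$, it enters none of the open balls removed in \eqref{Ej}.
Hence $x\in E_j$ for all large $j$, and
$$\mathcal L_{\eps_j}(u,x)\geq\mathcal L_{\eps_j}(V_j,x)\geq c_0 .$$
This contradicts \eqref{tail}. So $x\notin F$, and the curve lies in a compact subset of $\G\setminus F$.

For an arbitrary closed $F$, choose a finite or infinite sequence of distinct points $y_j$ that is dense in $F\setminus\{0\}$. Points have zero capacity by \eqref{dual}.
Run the same construction with $E_j=\{y_j\}$ in place of \eqref{Ej}. Then $\bigcup\Lambda_j=\{0,y_1,y_2,\dots\}$, and $u$ has all the required properties.
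\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Under the Cayley transform, contact forms on $S^{2n+1}\setminus K$ become forms $u^{2/n}\vartheta_0$ on $\HH^n\setminus F$. The set $F$ is closed, nonempty, and different from $\HH^n$.
Clearly (i) and (ii) each imply (iii). Theorem \ref{flat} gives (iii)$\Rightarrow$(iv)$\Rightarrow$(ii), and Theorem \ref{exist} gives (iv)$\Rightarrow$(i).
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor}}]
The Cayley transform is locally bi-Lipschitz for the Carnot--Carath\'eodory distances. If $\int\W\mu\,d\mu<\infty$, then $\mu(B_t(x))=o(t^n)$ as $t\to0$ for $\mu$-a.e.\ $x$.
Such a measure vanishes on every set of finite $n$-dimensional Hausdorff measure. By \eqref{dual}, $\capa F=0$ when $K$ has $\sigma$-finite measure.
A Legendrian submanifold is locally a Lipschitz image of a ball in $\mathbb R^n$, so it is covered.

A smooth knot in $S^3$ that is not Legendrian contains a short compact arc transverse to the contact planes and avoiding $p$. Along its image, parametrized as $x(a)$, we have $d(x(a),x(b))\geq c|a-b|^{1/2}$.
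The push-forward $\mu$ of $da$ satisfies $\mu(B_t(x))\leq C\min\{t^2,1\}$, with constants depending on the arc. So $\W\mu$ is bounded. By \eqref{dual}, $\capa F>0$, and (i) fails.
\end{proof}

\end{document}
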